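# Shifted QR for every matrix: a deterministic, backward stable Schur decomposition in O(n³ log(n/δ)) operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic rule for choosing shifts that converges globally on every complex matrix, including defective ones. From any starting vector it finds an eigenpair with backward error $\varepsilon$ in $O(\log(1/\varepsilon))$ shifted linear solves, independently of the dimension and of all condition numbers. This order is optimal for deterministic algorithms. The rule gives a QR shifting strategy of degree at most three that decouples every Hessenberg matrix to tolerance $\delta$ in $O(n^2\log(1/\delta))$ operations. It also gives a deterministic floating-point algorithm that computes a Schur decomposition with backward error $\delta$ in $O(n^3\log(n/\delta))$ operations with $O(\log(n/\delta))$ bits of precision. The absolute constants are large.

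## 1. Introduction

Grigori, Park and Simunec [11] prove local quadratic convergence of a randomized Jacobi–Davidson method. They assume a good starting space, a simple eigenvalue, uniform separation of the Ritz values, and a sketch that embeds a subspace depending on that same sketch. Behind such local results lies an old question:

> Can the shifts in an inverse-iteration method be chosen so that it converges rapidly for every matrix and every starting vector?

For the QR algorithm this question goes back to the 1960s. Forms of it were asked by Parlett, Moler, Demmel, Higham and Smale; see [2, Question 1].

Throughout, $\|\cdot\|$ is the Euclidean or spectral norm, and $A-z$ means $A-zI$. A Hessenberg matrix is *unreduced* if no subdiagonal entry vanishes.

### Previous results

For Hermitian matrices, Wilkinson's shift makes a subdiagonal entry smaller than $\delta$ in $O(\log(1/\delta))$ steps [10, 17]. For nonsymmetric matrices, real Rayleigh quotient iteration can fail on open sets [6].

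Banks, Garza-Vargas and Srivastava [2] obtained $O(\log(1/\delta))$ QR steps for diagonalizable matrices whose eigenvector condition number is at most a known $B$. Their steps have degree $k\approx\log B\log\log B$ and cost $O(n^2k\log k)$ each, including trial steps. They point out that this does not give one strategy for all matrices. General inputs are handled by a random perturbation.

The best bounds we know for the full eigenproblem on arbitrary inputs are below, with the failure probability of the randomized algorithms fixed.

| Source | Deterministic | Operations | Bits of precision |
|---|---|---|---|
| Banks, Garza-Vargas, Kulkarni, Srivastava [5] | no | $O(T_{\rm MM}(n)\log^2(n/\delta))$ | $O(\log^4(n/\delta)\log n)$ |
| Banks, Garza-Vargas, Srivastava [2–4] | no | $n^3\operatorname{polylog}(n/\delta)$ | $\operatorname{polylog}(n/\delta)$ |
| Colbrook [7] | no | $O(n^3\log^2(n/\delta))$ | $O(\log(n/\delta))$ |
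| Colbrook [8] | yes | $n^3\operatorname{polylog}(n/\delta)$ | exact arithmetic |
| **This paper** | **yes** | $O(n^3\log(n/\delta))$ | $O(\log(n/\delta))$ |

Here $T_{\rm MM}$ is the cost of stable matrix multiplication. Removing randomness and reducing precision are both raised as problems in [1, §3].

### New results

We use the standard floating-point model, as in [7]. Real arithmetic operations and square roots have relative error at most $\mathbf u$, and there is no overflow or underflow.

**Theorem A (Schur decomposition).** *There are an absolute constant $C$ and a deterministic floating-point algorithm with the following property. Given any $A\in\mathbb C^{n\times n}$ and $0<\delta\le1/2$, with $\mathbf u\le(\delta/n)^C$, it uses at most $Cn^3\log(n/\delta)$ operations. It returns an upper triangular $T$ and a matrix $\widetilde U$ such that, for some exactly unitary $U$,*
$$\|A-UTU^*\|\le\delta\|A\|,\qquad \|\widetilde U-U\|\le\delta .$$

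A QR step with shift polynomial $p$ factors $p(H)=QR$ and sets $H'=Q^*HQ$.

**Theorem B (one shifting strategy for all matrices).** *In exact arithmetic, there is a deterministic rule assigning to each unreduced upper Hessenberg $H$ with $\|H\|\le1$ a monic polynomial of degree at most three whose QR step satisfies*
$$|H'_{n,n-1}|\le\tfrac12|H_{n,n-1}|^2 .$$
*For every $0<\delta\le1/2$, some subdiagonal entry has modulus at most $\delta$ within $\lceil\log_2\log_2(2/\delta)\rceil$ steps. The total cost until this first happens, including the choice of shifts, is $O(n^2\log(1/\delta))$.*

The total cost has the same order as that of $\log(1/\delta)$ ordinary Hessenberg QR steps, the classical step count in the Hermitian case.

**Theorem C (the number of shifted solves).** *Let $0<\varepsilon\le1/2$.*

*(a) For every $A$ with $\|A\|\le1$ and every unit vector $b$, a deterministic algorithm finds $\lambda$ and $v\ne0$ with $\|(A-\lambda)v\|\le\varepsilon\|v\|$ using $O(\log(1/\varepsilon))$ solves of $(A-z)x=b$. Each solve may leave an arbitrary residual of norm at most $(\varepsilon/4)^{22}$. At a singular shift it may return a null vector instead.*

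*(b) Suppose a deterministic algorithm makes at most $k$ queries of the forms $w\mapsto Aw$ and $(z,w)\mapsto(A-z)^{-1}w$, and outputs $\lambda$ and $v\neq0$. If $n\ge2k+2$, then for some $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$ all its queries are defined and*
$$\|(A-\lambda)v\|\ge\tfrac16\,50^{-k-1}\|v\|.$$

Corollary 3 gives a sketched Jacobi–Davidson form of (a) that needs none of the four assumptions listed above.

**Scope.** These are complexity results, and the algorithm as stated is not practical: one round uses about $3\times10^6$ trial solves. We do not prove convergence of the Francis or Ritz-value shifts. The search does not control which eigenvalue it finds. Theorem A does not reach matrix multiplication time, and it does not produce the well-conditioned eigenbasis of [5, 8].

### Method and credit

The function $x(z)=(A-z)^{-1}b$ cannot be entire, by Liouville's theorem. We prove a finite version of this obstruction for *arbitrary* functions: a suitably scaled second divided difference can always be increased by a fixed factor, by moving to one of boundedly many smaller or larger triangles. Because the function is arbitrary, the inequality applies directly to computed solutions, rounding errors included. A large divided difference gives an approximate eigenvector. We then build the QR step from the same computed vectors.

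Searching nets of trial shifts from a fixed vector appears in [4]. Our two-scale inequality is in the spirit of proofs of Schauder estimates from Liouville theorems [15]. Building a QR step from a computed eigenvector, with residuals measured against its tails, is an idea of Mastronardi and Van Dooren [13].

## 2. An inequality for divided differences

Let $\omega=e^{2\pi\mathrm i/3}$. A *triangle* $\tau=(c,h)$, with $c,h\in\mathbb C$ and $h\ne0$, has vertices $c+\omega^kh$ for $k=0,1,2$. Let $F$ take values in a complex vector space with a seminorm. Its second divided difference at the vertices, and the *score* of $\tau$, are
$$F[\tau]=\frac1{3h^2}\sum_{k=0}^2\omega^kF(c+\omega^kh),\qquad \Phi_F(\tau)=|h|^{1/2}\,\|F[\tau]\|. \tag{1}$$

Let $\Lambda=\frac1{64}\mathbb Z[\omega]$, and let $\Omega$ be the closed regular hexagon with vertices $16e^{k\pi\mathrm i/3}$. Let $\mathcal C$ consist of two families:

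- the lattice triangles of side $1/64$ that tile $\Omega$, each written in one fixed way as $(c',h')$;
- the triangles $(0,z)$ with $z\in\Lambda\cap\partial\Omega$.

The *children* of $(c,h)$ are the triangles $(c+hc',hh')$ with $(c',h')\in\mathcal C$. Note that
$$|c'|\le16,\qquad 1/111\le|h'|\le16. \tag{2}$$
The vertices of $(c,h)$ and of its children all lie in its *grid* $c+h(\Lambda\cap\Omega)$. This grid has $N=3\cdot1024^2+3\cdot1024+1$ points.

**Lemma 1.** *For every function $F$ on the grid of $\tau$, some child $\tau'$ satisfies $\Phi_F(\tau')\ge\frac65\Phi_F(\tau)$.*

*Proof.* Passing to the function $z\mapsto F(c+hz)$ multiplies all corresponding scores by $|h|^{3/2}$. So assume $\tau=(0,1)$. Let $K$ be the largest score of a child.

Extend $F$ to a continuous function $f$ on $\Omega$ that is real-affine on each lattice triangle. It is Lipschitz and takes values in a finite-dimensional space. Apply the Cauchy–Pompeiu formula
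$$f(a)=\frac1{2\pi\mathrm i}\oint_{\partial\Omega}\frac{f(z)}{z-a}\,dz-\frac1\pi\iint_\Omega\frac{\bar\partial f(z)}{z-a}\,dx\,dy$$
at $a=1,\omega,\omega^2$. Since $\frac13\sum_k\omega^k/(z-\omega^k)=1/(z^3-1)$, we get
$$F[\tau]=\frac1{2\pi\mathrm i}\oint_{\partial\Omega}\frac{f(z)}{z^3-1}\,dz-\frac1\pi\iint_\Omega\frac{\bar\partial f(z)}{z^3-1}\,dx\,dy. \tag{3}$$

*The boundary term.* The substitution $z\mapsto\omega z$ shows that the contour integral is unchanged if $f$ is replaced by
$$g(z)=\tfrac13\sum_k\omega^kf(\omega^kz).$$
At a boundary lattice point, $g(z)=z^2F[(0,z)]$, so $\|g(z)\|\le|z|^{3/2}K\le64K$. Between consecutive boundary lattice points $g$ is affine, so this bound holds on all of $\partial\Omega$. The contour has length $96$, and $|z|\ge8\sqrt3$ on it. The first term of (3) therefore has norm at most
$$\frac{96\cdot64}{2\pi\big((8\sqrt3)^3-1\big)}K\le0.37K .$$

*The area term.* On a lattice triangle $(c',h')$ write $f(z)=a_0+a_1(z-c')+a_2\overline{(z-c')}$. Then (1) gives $F[(c',h')]=a_2\overline{h'}/h'^2$. Hence
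$$\|\bar\partial f\|=\|a_2\|\le|h'|^{1/2}K=(64\sqrt3)^{-1/2}K .$$
The mean of $|z^3-1|^{-2}$ on the circle $|z|=r\neq1$ is $|1-r^6|^{-1}$. By Cauchy–Schwarz and the substitution $t=r^2$,
$$\frac1\pi\iint_{\mathbb C}\frac{dx\,dy}{|z^3-1|}\le\int_0^\infty\frac{dt}{\sqrt{|1-t^3|}}\le\int_0^1\frac{dt}{\sqrt{1-t^2}}+\int_1^\infty\frac{dt}{t\sqrt{t-1}}=\frac{3\pi}2 .$$
So the second term of (3) has norm at most $\frac{3\pi}2(64\sqrt3)^{-1/2}K\le0.45K$.

Altogether, $\Phi_F(\tau)\le0.82K\le\frac56K$. ∎

## 3. The search

Let $\|A\|\le1$, $\|b\|=1$ and $0<\varepsilon\le1/2$. Put $M=4/\varepsilon\ge8$. A *solver*, called at a shift $z$, does one of two things:

- it reports *success*, with a vector $y\ne0$ satisfying $\|(A-z)y\|\le\varepsilon\|y\|$; or
- it returns a vector $x(z)$ with
$$\|x(z)\|\le M,\qquad r(z):=(A-z)x(z)-b,\qquad\|r(z)\|\le M^{-22}. \tag{4}$$

The solves in Theorem C(a) provide such a solver. Indeed, an approximate solution with $\|x\|>M$ satisfies $\|(A-z)x\|\le2\le\varepsilon\|x\|$, which is a success.

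**Algorithm.** If any call reports success, stop and output its $(z,y)$. Otherwise proceed as follows.

1. Set $\tau_0=(0,2)$ and call the solver at its vertices.
2. While $\|x[\tau_t]\|<M^3$, perform a *round*. Keep the three vectors at the vertices of $\tau_t$, and call the solver at its other grid points. Let $\tau_{t+1}$ be a child of highest score $\Phi_x$, breaking ties in a fixed order.
3. Let $z_1,z_2,z_3$ be the vertices of the final triangle $\tau$. Put
$$v_1=x(z_1),\qquad v_2=\frac{x(z_2)-x(z_1)}{z_2-z_1},\qquad v_3=x[\tau].$$
Set $d=2$ if $\|v_2\|\ge M^2$, and $d=3$ otherwise. Output $(z_d,v_d)$.

**Proposition 2.** *Allow an additive error of up to $10^{-3}$ in each norm and score that the algorithm compares. It stops after $O(\log M)$ rounds, and its output $(\lambda,v)$ satisfies $\|(A-\lambda)v\|\le\varepsilon\|v\|$. Every triangle examined has $M^{-11}\le|h|\le32M$, and every shift has modulus $O(M\log M)$. If step 3 is reached, then*
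$$\|(A-z_j)v_j-v_{j-1}\|\le M^{22}\max_k\|r(z_k)\|\qquad(j=2,3). \tag{5}$$

*Proof.* For the exact solutions $(A-z)^{-1}b$, the divided difference on $\tau_0$ is $(A^3-8)^{-1}b$, which has norm at least $1/9$. Also $\|(A-z)^{-1}\|\le1$ when $|z|=2$. Writing $\Phi_t=\Phi_x(\tau_t)$, we obtain
$$\Phi_0\ge\sqrt2\left(\tfrac19-\tfrac14M^{-22}\right)\ge\tfrac17 .$$
Lemma 1 and induction give
$$\Phi_{t+1}\ge\tfrac65\Phi_t-0.002\ge\tfrac76\Phi_t. \tag{6}$$

By (1) and (4), $\frac17\le\Phi_t\le M|h_t|^{-3/2}$. Hence $|h_t|\le(7M)^{2/3}\le2M$.

If a round is performed at $\tau_t$, then $\|x[\tau_t]\|\le2M^3$, and so
$$\tfrac17\left(\tfrac76\right)^t\le\Phi_t\le2M^3|h_t|^{1/2}\le M^4 .$$
This gives both $t=O(\log M)$ and $|h_t|\ge1/(196M^6)$. Since $196\cdot111<8^5\le M^5$, the claimed bounds on $|h|$ follow from (2). The grid of $\tau_t$ and the next centre lie within $32M$ of $c_t$, which bounds the shifts.

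Suppose step 3 is reached. Taking divided differences of $(A-z)x(z)=b+r(z)$ by the Leibniz rule gives
$$(A-z_2)v_2=v_1+\frac{r(z_2)-r(z_1)}{z_2-z_1},\qquad (A-z_3)v_3=v_2+r[\tau]. \tag{7}$$
Since $|h|\ge M^{-11}$, this proves (5). The right side of (5) is at most $1$. The relative residual of the output is therefore at most
$$\frac{M+1}{M^2-1}\quad(d=2),\qquad\text{or}\qquad\frac{M^2+2}{M^3-1}\quad(d=3).$$
Both are at most $2/M<\varepsilon$. ∎

Each round makes fewer than $N$ calls, so Theorem C(a) follows.

### The Jacobi–Davidson form

Let $\Pi$ be a projector with kernel $\operatorname{span}(b)$, either orthogonal as in [16] or sketch-orthogonal as in [11]. The Jacobi–Davidson correction equation at $b$ with shift $z$ is
$$\Pi(A-z)t=-\Pi(A-z)b,\qquad \Pi t=t .$$
It says that $y=b+t$ satisfies
$$(A-z)y=\alpha b,\qquad y\ne0, \tag{8}$$
for some scalar $\alpha$. We use the homogeneous form (8), which is always solvable because it has $n$ equations in $n+1$ unknowns.

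The *exact solver* takes a fixed solution of (8) for each $z$. It reports success if $\|\alpha b\|\le\varepsilon\|y\|$, and otherwise returns $y/\alpha$. With this solver, the search is a Jacobi–Davidson process anchored at $b$, with new rules for the shifts and the extraction.

**Corollary 3.** *Let $0<p<1$, and let $S$ be an $s\times n$ matrix of independent $\mathcal N(0,1/s)$ entries, with $s\ge C\log(1/(\varepsilon p))$ for a suitable absolute $C$. Run the search in exact arithmetic with the exact solver, replacing every norm $\|w\|$ in its tests and scores by $\|Sw\|$. For every $A$ with $\|A\|\le1$ and every unit $b$, with probability at least $1-p$ it stops after $O(\log(1/\varepsilon))$ solves with $\|(A-\lambda)v\|\le4\varepsilon\|v\|$.*

*Proof.* Let $L=\lceil C'\log M\rceil$ with $C'$ large. There are $|\mathcal C|^L$ sequences of $L$ successive children starting from $\tau_0$. For each sequence, take the span of $b$ and the solutions of (8) on all its grids. These subspaces have dimension $O(L)$ and do not depend on $S$.

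On a fixed $k$-dimensional subspace, the inequalities $\frac12\|w\|\le\|Sw\|\le2\|w\|$ hold except with probability $e^{O(k)-cs}$, where $c>0$ is absolute [9]. By a union bound, they hold on all our subspaces with probability at least $1-p$.

On that event the initial sketched score is at least $1/14$. Lemma 1 applies to the seminorm $\|S\cdot\|$, so the score grows by $6/5$ in each round. As above, the score is at most $M^3(14M)^{1/3}$ whenever a round is performed. So the search stops within $L$ rounds.

The success test, or (7) with $r=0$, gives $\|S(A-\lambda)v\|\le\varepsilon\|Sv\|$. Both $v$ and $(A-\lambda)v$ lie in one of our subspaces, and the conclusion follows. ∎

## 4. Proof of Theorem B

Put $\beta=|H_{n,n-1}|$. Run the search with the exact solver, taking
$$A=H^{\mathsf T},\qquad b=e_n,\qquad\varepsilon=\beta^2/2 .$$
Since $H$ is unreduced, the first $n-1$ equations of (8) determine $y$ from $y_1=1$ by substitution. Thus each solve costs $O(n^2)$, and $\alpha=0$ exactly when $z$ is an eigenvalue.

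If the search ends with success at $\lambda$, choose $p(z)=z-\lambda$. Otherwise choose $p(z)=\prod_{j\le d}(z-z_j)$.

If $p(H)$ is singular, then one of the shifts is an eigenvalue, so we are in the case of success. The first $n-1$ columns of $H-\lambda=QR$ are independent, so $R_{nn}=0$. The last row of $H'=RQ+\lambda$ is then $\lambda e_n^{\mathsf T}$.

If $p(H)$ is invertible, (7) or (8) shows that the output $v$ has $v^{\mathsf T}$ parallel to $e_n^{\mathsf T}p(H)^{-1}$. From $p(H)=QR$ we get $e_n^{\mathsf T}Q^*=R_{nn}e_n^{\mathsf T}p(H)^{-1}$. Therefore
$$|H'_{n,n-1}|\le\|e_n^{\mathsf T}Q^*(H-\lambda)Q\|=\frac{\|(H^{\mathsf T}-\lambda)v\|}{\|v\|}\le\frac{\beta^2}2 .$$

Along the iteration, $\ell_t=\log_2(2/\beta_t)$ satisfies $\ell_0\ge1$ and $\ell_{t+1}\ge2\ell_t$. This gives the bound on the number of steps. Step $t$ costs $O(n^2\ell_t)$, and the $\ell_t$ with $\beta_t>\delta$ sum to at most $2\log_2(2/\delta)$. ∎

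## 5. Floating-point arithmetic

QR steps can be forward unstable [14]. A step carried out by bulge chasing would commit different rounding errors from the trial solves, and might not deflate. We therefore build the unitary transformation from the stored trial solutions. We work in the mirror image of §4, with right eigenvectors and deflation at the top.

**Conventions.** Fix $0<\varepsilon\le1/2$ with $n\le1/\varepsilon$. A quantity is *moderate* if its size is at most $\varepsilon^{-C}$, and *negligible* if its size is at most $\mathbf u\,\varepsilon^{-C}$, for an absolute constant $C$. Only finitely many such constants occur below, and none depends on $\mathbf u$. We assume $\mathbf u\le\varepsilon^{C_0}$, with $C_0$ chosen last. Each negligible quantity is then smaller than any fixed power of $\varepsilon$ that we require.

We use the following standard facts, for matrices of order at most $n$ and moderate norm ([12, Chapters 3 and 19], [18, Chapter 6]).

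- A computed inner product $x^*y$ has error $O(n\mathbf u)\sum_j|x_j||y_j|$.
- Givens QR factorization and Householder reduction to Hessenberg form have negligible backward error with respect to an exactly unitary matrix.
- The stored rotations or reflectors apply that unitary matrix, or its adjoint, with negligible normwise relative error.

**Proposition 4 (one deflation).** *Let $H$ be upper Hessenberg of order $m$, with $2\le m\le n$, $\|H\|\le1$, and $|H_{i+1,i}|\ge\varepsilon$ for all $i$. In $O(m^2\log(1/\varepsilon))$ floating-point operations one can compute a representation of an exactly unitary $Q$ with these properties.*

*(i) Setting to zero the $(2,1)$ entry of $Q^*HQ$ and all entries below its subdiagonal changes it by at most $2\varepsilon$ in norm.*

*(ii) $Q$ and $Q^*$ can be applied to a vector in $O(m)$ operations, with negligible normwise relative error.*

*Proof.* Let $V_i=\operatorname{span}(e_1,\dots,e_i)$, with $V_0=\{0\}$. Let $P_i$ be the orthogonal projector onto coordinates $i,\dots,m$. Because $H$ is Hessenberg,
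$$HV_{i-1}\subseteq V_i,\qquad P_{i+1}(H-z)=P_{i+1}(H-z)P_i. \tag{9}$$
Call $y\ne0$ *graded for $z$* if, with $\gamma$ negligible,
$$\|P_{i+1}(H-z)y\|\le\gamma\|P_iy\|\qquad(1\le i<m). \tag{10}$$

**Step 1: running the search.** Take $b=e_1$. Let $z$ be a moderate shift, known with negligible error. Evaluate Hyman's recurrence [12, §14.6] in floating point:
$$y_m=1,\qquad y_{i-1}=\frac{zy_i-\sum_{j\ge i}H_{ij}y_j}{H_{i,i-1}}\quad(i=m,\dots,2),\qquad \alpha=\sum_jH_{1j}y_j-zy_1 .$$
These numbers are at most $\varepsilon^{-O(m)}$, so their growth requires only $O(\log(1/\varepsilon))$ exponent bits.

By the inner-product bound, for $i\ge2$ the $i$th entry of $(H-z)y$ is a negligible multiple of $\|P_{i-1}y\|$. The first entry differs from $\alpha$ by a negligible multiple of $\|y\|$. In particular, $y$ is graded for $z$.

Report success if the computed value of $|\alpha|/\|y\|$ is at most $\varepsilon/2$. Otherwise return the computed quotient $x(z)=y/\alpha$. It has norm at most $M$ and a negligible residual, so it satisfies (4). It is also graded, because by (9) an entrywise relative error $O(\mathbf u)$ preserves (10) with a larger negligible $\gamma$.

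The discrete choices made by the search define exact triangles, and the machine holds approximations to them. We argue by induction on the rounds. The bounds on $|h|$ and $|z|$ that Proposition 2 gives for a round use only the outcomes of earlier rounds. Given these bounds, $O(\log M)$ updates of $(c,h)$ leave a negligible absolute error in each shift and a negligible relative error in $h$. The solver is therefore valid in this round, and the computed norms and scores have negligible errors. So Proposition 2 applies. The cost is $O(m^2\log M)$.

In the case of success, set $d=1$, let $z_1$ be the successful shift, and let $x_1=v_1$ be $y$ scaled by a power of two to have norm in $[1/2,2]$. Otherwise set $x_k=x(z_k)$, and let the $v_j$ be the exact divided differences of these stored vectors. In both cases we have $d\le3$ and the following:

- The points $z_1,\dots,z_d$ are moderate and at mutual distances at least $M^{-11}$.
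- Each $x_k$ is graded for $z_k$, and $\|x_k\|$ and $\|x_k\|^{-1}$ are moderate. For $d\ge2$ the last claim follows from (4).
- $\|(H-z_d)v_d\|\le\varepsilon\|v_d\|$ and $\|v_d\|\ge1/2$.
- By (5), $(H-z_j)v_j-v_{j-1}$ is negligible for $2\le j\le d$.

The vectors $v_j$ can be computed with negligible error. If $m\le3$, take for $Q$ a Householder reflector whose first column is parallel to the computed $v_d$. All the entries in (i) then lie in the first column, and (i) and (ii) follow. From now on assume $m\ge4$.

**Step 2: the tails are independent.** We show that there are $0<\theta\le1$ and $K$, with $\theta^{-1}$ and $K$ moderate, such that
$$\|P_{i+1}x_k\|\ge\theta\|P_ix_k\|\qquad(1\le i<m), \tag{11}$$
and, for all scalars $a_1,\dots,a_d$,
$$\max_k|a_k|\,\|P_ix_k\|\le K\Big\|P_i\sum_ka_kx_k\Big\|\qquad(1\le i\le m-d+1). \tag{12}$$

Let $B=2+\max_k|z_k|$. Row $i+1$ of $(H-z_k)x_k$, together with (10), gives
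$$\varepsilon|(x_k)_i|\le(B-1)\|P_{i+1}x_k\|+\gamma\|P_ix_k\| .$$
Hence $(\varepsilon-\gamma)\|P_ix_k\|\le B\|P_{i+1}x_k\|$. This proves (11) with $\theta=\varepsilon/(2B)$. In particular, no tail vanishes.

Let $s$ be the left side of (12), and relabel for this paragraph so that the maximum occurs at $k=1$. Define
$$w_0=P_i\sum_ka_kx_k,\qquad w_l=P_{i+l}(H-z_{l+1})w_{l-1}\quad(1\le l<d).$$
By (9) and (10), for any $z$ the vector $P_{j+1}(H-z)P_jx_k$ differs from $(z_k-z)P_{j+1}x_k$ by at most $\gamma\|P_jx_k\|$. Using this $d-1\le2$ times gives
$$w_{d-1}=a_1\prod_{l=2}^d(z_1-z_l)\,P_{i+d-1}x_1+e,$$
where $\|e\|$ is a negligible multiple of $s$. By (11), the main term has norm at least $(\theta M^{-11})^{d-1}s$. On the other hand, $\|w_{d-1}\|\le B^{d-1}\|w_0\|$. This proves (12) with $K=2(BM^{11}/\theta)^2$.

Taking $i=1$ shows that the smallest singular value of $[x_1,\dots,x_d]$ has a moderate reciprocal. The same holds for $[v_d,\dots,v_1]$, since Newton's interpolation formula expresses the $x_k$ in terms of the $v_j$ with moderate coefficients.

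**Step 3: the unitary matrix.** Let $X=\operatorname{span}(x_1,\dots,x_d)$. By (12) with $i=m-d+1$, the vectors
$$v_d,\dots,v_1,\ e_1,\dots,e_{m-d}$$
form a basis. Let $Q=[q_1,\dots,q_m]$ be its exact Gram–Schmidt orthonormalization, and let $W_j=\operatorname{span}(q_1,\dots,q_j)$. Then $W_j=X+V_{j-d}$ for $j\ge d$. With exact solves, this $Q$ would perform the mirrored QR step with shifts $z_1,\dots,z_d$.

We claim that $\operatorname{dist}(Hw,W_{j+1})$ is negligible for every unit vector $w\in W_j$ and every $j<m$.

If $j<d$, then $w$ is a combination of $v_d,\dots,v_{d-j+1}$ with moderate coefficients. The claim follows because each $Hv_l-z_lv_l-v_{l-1}$ with $l\ge2$ is negligible.

If $j\ge d$, put $i=j-d+1$ and write $w=w'+\sum_ka_kx_k$ with $w'\in V_{i-1}$. Then $Hw'\in V_i$. Modulo $W_{j+1}=X+V_i$, the vector $Hx_k$ equals $P_{i+1}(H-z_k)x_k$. By (10) and (12),
$$\operatorname{dist}(Hw,W_{j+1})\le\gamma\sum_k|a_k|\,\|P_ix_k\|\le3\gamma K\|P_iw\|\le3\gamma K .$$
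This proves the claim.

Consequently, the part of $Q^*HQ$ below the subdiagonal is negligible. The $(2,1)$ entry has modulus at most $\|(H-z_d)q_1\|\le\varepsilon$. This proves (i).

**Step 4: computing the columns of $Q$.** The first $d$ columns come from Gram–Schmidt on $[v_d,\dots,v_1]$.

For $1\le i\le m-d$, the space $W_{d+i-1}$ is the orthogonal sum $V_{i-1}\oplus P_iX$. So $q_{d+i}$ is the last Gram–Schmidt vector of
$$Y_i=\left[\frac{P_ix_1}{\|P_ix_1\|},\dots,\frac{P_ix_d}{\|P_ix_d\|},\ e_i\right].$$
Suppose $w=Y_ia$. Apply $P_{i+1}$, which removes $e_i$, and use (11) and (12). This gives $|a_k|\le(K/\theta)\|w\|$ for $k\le d$, and then $|a_{d+1}|\le(1+3K/\theta)\|w\|$. So the smallest singular value of $Y_i$ has a moderate reciprocal.

Gram–Schmidt on at most four such columns consists of a bounded number of inner products, vector updates, and normalizations of vectors whose norms have moderate reciprocals. Its forward error is therefore negligible.

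We compute each column separately in this way, in $O(m)$ operations. In $O(m^2)$ operations we obtain $\widetilde Q$ with $\|\widetilde Q-Q\|$ negligible. Column $d+i$ of $\widetilde Q$ is supported on coordinates $i,\dots,m$, so $\widetilde Q^*$ has lower bandwidth at most $d$.

**Step 5: a fast representation.** A Givens QR factorization of $\widetilde Q^*$ uses at most $3m$ rotations and $O(m^2)$ operations. Let $G$ be the associated exactly unitary factor. The computed triangular factor $\widetilde R$ is negligibly close to the unitary matrix $G^*Q^*$.

In any partition of a unitary matrix into $2\times2$ blocks with square diagonal blocks, the two off-diagonal blocks have equal Frobenius norms. Since the strictly lower part of $G^*Q^*$ is negligible, so is its strictly upper part. Hence $\widetilde R$ is negligibly close to the diagonal unitary matrix $D$ formed from the phases of its diagonal entries.

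Thus $\|Q^*-GD\|$ is negligible. The stored rotations and phases give (ii). ∎

### Proof of Theorem A

The cases $n=1$ and $A=0$ are trivial. Otherwise, scale by a power of two so that $1/4\le\|A\|_F\le3/4$. Then $1/(4\sqrt n)\le\|A\|\le3/4$. Choose a power of two $\varepsilon$ with
$$\frac{\delta}{64n^2}\le\varepsilon\le\frac{\delta}{32n^2}.$$
Since $\varepsilon\ge(\delta/n)^5$, the precision hypothesis gives $\mathbf u\le\varepsilon^{C_0}$ when $C\ge5C_0$.

Reduce $A$ to Hessenberg form by Householder reflectors, in $O(n^3)$ operations. While some subdiagonal entry is nonzero, perform one of the following passes.

- If a nonzero subdiagonal entry has computed modulus at most $2\varepsilon$, set it to zero.
- Otherwise, apply Proposition 4 to a maximal unreduced diagonal block of order at least two. Apply the resulting similarity, extended by the identity, to the whole matrix, and update the accumulated unitary factor. Then set to zero the entries listed in (i).

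Each pass preserves Hessenberg form and the existing subdiagonal zeros, and creates at least one new zero. So there are at most $n-1$ passes, and the final matrix $T$ is upper triangular.

Each pass differs from an exact unitary similarity by at most $3\varepsilon$ in norm. So does the initial reduction, including any rounding of the input. These errors add, and their total is at most
$$3n\varepsilon\le\frac{3\delta}{32n}\le\delta\|A\| .$$
The bound $3\delta/(32n)<1/4$ also keeps the norm of every intermediate matrix below $1$, as Proposition 4 requires.

Let $U$ be the product of the exact unitary transformations. By (ii), the computed product $\widetilde U$ is negligibly close to $U$. Each pass costs $O(n^2\log(1/\varepsilon))$, so the total cost is $O(n^3\log(n/\delta))$. ∎

## 6. Proof of Theorem C(b)

We answer the queries while constructing $A$. We maintain subspaces $\mathcal D\subseteq\mathcal U\subseteq\mathbb C^n$, a linear map $A:\mathcal D\to\mathcal U$, and numbers $\rho\ge1/2$ and $\sigma>0$ with $\rho+3\sigma\le1$, such that
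$$\|Ay\|\le\rho\|y\|,\qquad\|(A-\zeta)y\|\ge\sigma\|y\|\qquad(y\in\mathcal D,\ \zeta\in\mathbb C). \tag{13}$$
Initially $\mathcal D=\mathcal U=\{0\}$, $\rho=1/2$ and $\sigma=1/6$. We show that each query can be answered so that (13) holds with $(\rho+2\sigma,\sigma/50)$ in place of $(\rho,\sigma)$. This update preserves $\rho+3\sigma\le1$.

If the answer is already determined by $A$ on $\mathcal D$, give it. Otherwise add the query vector $w$ to $\mathcal U$, choose a unit vector $e\perp\mathcal U$, and add $e$ too. We then extend $A$ to one new vector $g\notin\mathcal D$ in a way that determines the answer.

**The extension and its norm.** Write a vector of the new domain as $y=y_0+ag$ with $y_0\in\mathcal D$.

For a product query, let $g$ be a unit vector in $\mathcal D+\operatorname{span}(w)$ orthogonal to $\mathcal D$. Set $Ag=\rho e$. The norm bound $\rho$ is preserved.

For a solve at $z$, let $f$ be a unit vector in $(A-z)\mathcal D+\operatorname{span}(w)$ orthogonal to $(A-z)\mathcal D$. Note that $f\perp e$. Set
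$$g=e+\kappa f,\qquad(A-z)g=\mu f,$$
with the following parameters.

- If $|z|\le\rho+\sigma$, take $\kappa=0$ and $\mu=\sigma$, and put $\Delta=\sigma$. Then
$$\|Ay\|\le\|Ay_0+aze\|+\sigma|a|\le(\rho+2\sigma)\|y\|.$$
- If $|z|>\rho+\sigma$, take $\kappa=\bar z/\rho$ and $\mu=\rho-|z|^2/\rho$, and put $\Delta=|z|-\rho$. Then $Ag=ze+\rho f$, so $\|Ag\|=\rho\|g\|$. Also $(Ag)^*Ay_0=\rho zf^*y_0=\rho^2g^*y_0$. Hence
$$\rho^2\|y\|^2-\|Ay\|^2=\rho^2\|y_0\|^2-\|Ay_0\|^2\ge0.$$

In both cases,
$$\Delta\ge\sigma,\qquad\|(A-z)y_0\|\ge\Delta\|y_0\|,\qquad\Delta\|g\|\le|\mu|\le\sqrt2\,\Delta\|g\|,\qquad\|g\|\le1+2|z|. \tag{14}$$

**The residual bound.** Put $r=\|(A-\zeta)y\|$. We must show that $\sigma\|y\|\le50r$. If $|\zeta|>2$ then $r\ge\|y\|$, so assume $|\zeta|\le2$. It suffices to prove
$$\sigma\|ag\|\le14r\qquad\text{and}\qquad\|(A-\zeta)ag\|\le28r, \tag{15}$$
because (13) then gives $\sigma\|y_0\|\le29r$. Since $\|A-\zeta\|\le3$, the bound $\|ag\|\le7r$ implies (15).

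For a product query, the $e$-component of $(A-\zeta)y$ gives $\rho|a|\le r$, so $\|ag\|\le2r$.

For a solve, that component gives $|a||z-\zeta|\le r$. There are three cases.

1. If $|z|>3$, then $\|g\|\le7(|z|-2)\le7|z-\zeta|$, so $\|ag\|\le7r$.
2. If $|z|\le3$ and $|z-\zeta|>\Delta/2$, then $\|g\|\le7$ and $\Delta|a|\le2r$. Hence $\sigma\|ag\|\le14r$, and
$$\|(A-\zeta)ag\|\le|a|\big(|\mu|+|z-\zeta|\,\|g\|\big)\le7(2\sqrt2+1)r\le28r .$$
3. If $|z-\zeta|\le\Delta/2$, we argue directly. The orthogonality of $f$ and (14) give
$$\|(A-z)y\|^2=\|(A-z)y_0\|^2+|a\mu|^2\ge\Delta^2\big(\|y_0\|^2+\|ag\|^2\big)\ge\tfrac12\Delta^2\|y\|^2 .$$
Hence $r\ge(2^{-1/2}-\frac12)\Delta\|y\|\ge\sigma\|y\|/5$.

**Conclusion.** Treat the output vector $v$ as one further product query, so that $v\in\mathcal D$. The whole construction uses at most $2k+2$ dimensions, and (13) gives the stated lower bound.

It remains to extend $A$ to $\mathbb C^n$. Every extension has the form $AP_{\mathcal D}+Z$, where $P_{\mathcal D}$ is the orthogonal projector onto $\mathcal D$ and $Z$ vanishes on $\mathcal D$. For each queried shift $z$, the map $A-z$ is injective on $\mathcal D$, so it has an invertible extension. Thus $\det(AP_{\mathcal D}+Z-z)$ is a nonzero polynomial in $Z$.

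Since $\rho<1$, we can choose $Z$ of norm less than $1-\rho$ outside the zero sets of these finitely many polynomials. The resulting matrix has norm at most one, makes every query well defined, and agrees with every answer given. ∎
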